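\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{hypothesis}[lemma]{Hypothesis}
\numberwithin{equation}{section}
\newenvironment{Proof}{\noindent{\bfseries Proof. }}{\hfill$\blacksquare$\medskip\par}
\newenvironment{Proofof}[1]{\noindent{\bfseries Proof of #1. }}{\hfill$\blacksquare$\medskip\par}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\kb}{{\boldsymbol{k}}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jx}{\langle x\rangle}

\title{Birkhoff normal form and almost global existence\\ for nonlinear Schr\"odinger equations\\ with a multiplicative potential}
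\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study small solutions of nonlinear Schr\"odinger equations in any dimension, with a potential that acts by {\em multiplication}. We prove that the eigenvalues of a Schr\"odinger operator with a {\em generic} potential satisfy Diophantine conditions of all orders, both on $\R^d$ with a trap and on any closed manifold. A Birkhoff normal form then shows that regular solutions of size $\eps$ exist, stay small and almost preserve their actions up to time $\eps^{-r}$, for every $r$. On $\R^d$ the potentials are smooth, and the result covers all small data in a weighted Sobolev space. It applies to the Gross--Pitaevskii equation in a generic trap, including energy supercritical nonlinearities. On closed manifolds the potentials have finite smoothness, and the data must satisfy compatibility conditions.
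\end{abstract}

\tableofcontents

\section{Introduction}

This paper deals with the nonlinear Schr\"odinger equation
\begin{equation}
\label{NLS}
i\partial_t u=-\Delta u+V(x)u+G(u),\qquad x\in X,
\end{equation}
where $G$ is a smooth Hamiltonian nonlinearity vanishing at least to second order. Either $X=\R^d$ and $V$ is a trapping potential, or $X$ is a closed Riemannian manifold. The model case is the Gross--Pitaevskii equation. The linear part has discrete spectrum, so solutions do not disperse. If $G$ vanishes to order $n$, local theory controls smooth solutions of size $\eps$ for a time of order $\eps^{1-n}$. Conservation of energy does not control higher Sobolev norms, and for supercritical nonlinearities it does not extend the lifespan. The problem of {\em almost global existence} is to reach the time $\eps^{-r}$, for every $r$, when $V$ is generic.

In dimension one, results of this kind go back to {\sc Bourgain} \cite{Bou96} and {\sc Bambusi \& Gr\'ebert} \cite{BG06}. In higher dimension, the multiplication by $V$ has been replaced with a nonlocal operator whose eigenvalues can be prescribed directly. On tori this is a convolution \cite{BG06,BFM,BeG25}. On $\R^d$, {\sc Gr\'ebert, Imekraz \& Paturel} \cite{GIP} add a Hermite multiplier to $-\Delta+|x|^2$. {\sc Bernier \& Gr\'ebert} \cite{BeG22} describe the convolution as a toy model and explain why it is used: for a true potential, multiple eigenvalues do not depend smoothly on $V$, and eigenfunctions are poorly localized. Their results for multiplicative potentials, like those of {\sc Abou Khalil} \cite{AK} for the harmonic oscillator, concern the low modes in dimension one. {\sc Bambusi, Bernier, Gr\'ebert \& Imekraz} \cite{BBGI}, extending \cite{BFG}, proved an abstract almost global existence theorem that applies on any closed manifold. It assumes a non resonance condition, as well as tame and multilinear estimates of all orders. In its applications the frequencies are explicit functions of a parameter. To our knowledge, the problem for \eqref{NLS} itself has remained open in dimension $d\geq2$.

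The main missing ingredient is spectral. Generic simplicity of the eigenvalues $\lambda_j$ of $-\Delta+V$ is due to {\sc Albert} \cite{Alb} and {\sc Uhlenbeck} \cite{Uhl}, and generic rational independence is known for Dirichlet problems \cite{PS,MS}. These results give no lower bound on small divisors. For continuum alloy type models, {\sc Dietlein \& Elgart} \cite{DE} bound the level spacing at the bottom of the spectrum, but by less than any power of the size of the system.

We prove two results.
\begin{itemize}
\item For almost every $V$ in an explicit family of arbitrarily small perturbations of any given smooth potential, and for every $q$,
\begin{equation}
\label{Eintro}
|k_1\lambda_1+\cdots+k_K\lambda_K|\geq\gamma K^{-\alpha}\quad\mbox{for integers with}\quad 0<\textstyle\sum|k_j|\leq q,
\end{equation}
with $\gamma$ and $\alpha$ independent of $K$ (Theorem \ref{Tgen}). Nothing is assumed on the underlying classical flow.
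\item Condition \eqref{Eintro} implies almost global existence and almost preservation of the actions (Theorem \ref{Tmain}). This uses a fixed number of derivatives of $V$, independent of $r$, and no multilinear estimates of eigenfunctions.
\end{itemize}
Together they solve the problem for generic smooth traps on $\R^d$, in every dimension and for every smooth Hamiltonian nonlinearity (Theorem \ref{Ttrap}).

The scope of these results is as follows. As in \cite{BBGI}, and in contrast with \cite{BG06,GIP}, we control a Sobolev norm of any prescribed order, but the data must be small in a higher one. On $\R^d$, the perturbation of the trap decays together with as many derivatives as we wish, while its higher derivatives may grow polynomially. On a closed manifold it has finite smoothness, which \eqref{Eintro} makes unavoidable in general, and the data have to lie close to a set defined by compatibility conditions. We do not treat $C^\infty$ potentials on closed manifolds.

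\section{Description of the method}

Our starting point is the work of {\sc Faou, Gr\'ebert \& Paturel} \cite{FGP} on splitting schemes. Their small divisors cannot be bounded in terms of the third largest index, as required in \cite{BG06}. They use instead a bound in terms of the {\em largest} index $K$. Such a bound is generic, and it suffices to put $K\leq\eps^{-\sigma}$ modes in integrable normal form, because every power of $K$ that is lost is paid for by a small power of $\eps$. Condition \eqref{Eintro} is a bound of this type, and we use the same cut-off.

In \cite{FGP} there are no modes beyond $K$. Here we have to show that these modes stay almost empty in the normal form variables. They are almost empty at $t=0$, because the solution is smooth in time. Their total mass is almost conserved, because the resonant terms that change it contain at least three of them. Interpolation with a higher norm, which grows only polynomially in time, then closes the argument. Combining a normal form with a polynomial growth bound is an idea of \cite{BFG,BBGI}. We obtain the growth bound from a modified energy built on time derivatives, in the manner of {\sc Planchon, Tzvetkov \& Visciglia} \cite{PTV}. We solve the homological equation by integrating along the linear flow against a filter, a device known from quasi-adiabatic continuation \cite{HW}. All of this takes place in Sobolev spaces of fixed order.

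The heart of the paper is the genericity of \eqref{Eintro}. We first separate the eigenvalues. The sum $\lambda_1+\cdots+\lambda_j$ is a concave Lipschitz function of $V$, so its second derivative is bounded on average. Small gaps force large second derivatives, and so they are rare.

We then consider $F=\sum k_j\lambda_j$. Its gradient is $\sum k_j\phi_j^2$, where the $\phi_j$ are the eigenfunctions, and we have no lower bound for it. We use the Hessian instead, and test it on potentials that oscillate much faster than the $\phi_j$. The resulting WKB expansion determines all the sums $\sum k_j\phi_j\partial^\beta\phi_j$ at a point. These determine $\sum k_j\lambda_j^n\phi_j^2$ for all $n$, and hence each $k_j\phi_j^2$. So the Hessian cannot be very small. Every step loses a power of the largest index, and this is the loss that the scheme of \cite{FGP} can afford.

\section{Setting of the problem}

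\subsection{Hamiltonian formalism}

Let $X$ be $\R^d$ or a smooth closed Riemannian manifold of dimension $d\geq1$. In the second case $\Hc^l$ is the Sobolev space $H^l(X,\C)$. In the first case we fix $\nu>0$ and define $\Hc^l$ by
$$
\|u\|_{\Hc^l}^2=\sum_{|\beta|+i\leq l}\|\jx^{i\nu/2}\partial^\beta u\|_{L^2}^2 .
$$
This norm is equivalent to $\|u\|_{H^l}+\|\jx^{l\nu/2}u\|_{L^2}$. We set $p_0=d+1$ and fix an {\em even} integer $p\geq4p_0$. For integers $l\geq p_0$ and $l_1,l_2\geq0$ with $l_1+l_2\leq l$, we have the usual product estimates
\begin{align}
\|uv\|_{\Hc^l}&\leq C\big(\|u\|_{\Hc^l}\|v\|_{\Hc^{p_0}}+\|u\|_{\Hc^{p_0}}\|v\|_{\Hc^l}\big),\label{Etame}\\
\|uv\|_{\Hc^{l-l_1-l_2}}&\leq C\|u\|_{H^{l-l_1}}\|v\|_{\Hc^{l-l_2}}.\label{Eprod}
\end{align}

Gradients are taken with respect to $(u,v)=\mathrm{Re}\int u\bar v$. A real function $F$ has the Hamiltonian vector field $X_F=-i\nabla F$, with flow $\varphi_F^t$. The Poisson bracket is $\{F_1,F_2\}=(\nabla F_1,X_{F_2})$.

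\subsection{Hypothesis}

We identify $\C$ with $\R^2$ and assume that $G=\nabla g$, where $g\in C^\infty(\R^2,\R)$ and $g(u)=O(|u|^3)$ near $0$. Then $u\mapsto G(u)$ is smooth on $\Hc^l$ for $l\geq p_0$, with derivatives bounded on bounded sets. Writing $T=-\Delta+V$, the Hamiltonian of \eqref{NLS} is
$$
H=H_0+P,\qquad H_0(u)=\tfrac12(Tu,u),\qquad P(u)=\int_Xg(u).
$$

\begin{hypothesis}
\label{H1}
The potential $V$ is real and of class $C^{p+1}$. If $X=\R^d$, then moreover
$$
V\geq C^{-1}\jx^\nu-C,\qquad |x\cdot\nabla V|+\sum_{|\beta|\leq p+1}|\partial^\beta V|\leq C\jx^\nu .
$$
\end{hypothesis}

Let $\lambda_1\leq\lambda_2\leq\cdots$ be the eigenvalues of $T$, and $(\phi_j)$ a real orthonormal basis of eigenfunctions. Weyl's law and the min-max principle give
\begin{equation}
\label{Eweyl}
C^{-1}j^\mu-C\leq\lambda_j\leq Cj^\mu,
\end{equation}
where $1/\mu=d/2$ on a closed manifold and $1/\mu=d/2+d/\nu$ on $\R^d$. For $u=\sum\xi_j\phi_j$ we define the {\em actions} and the spectral norms
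$$
I_j(u)=|\xi_j|^2,\qquad\|u\|_l^2=\sum_jj^{\mu l}|\xi_j|^2 ,
$$
and we let $B(\rho)=\{\|u\|_p\leq\rho\}$. The linear flow $S^t=e^{-itT}$ preserves all these norms.

By elliptic regularity, $T$ has form domain $\Hc^1$, and for a large constant $C$ the operator $T+C$ is an isomorphism from $\Hc^{l+2}$ to $\Hc^l$ for $0\leq l\leq p+1$. Hence
\begin{equation}
\label{Eequiv}
\|\cdot\|_l\mbox{ and }\|\cdot\|_{\Hc^l}\mbox{ are equivalent for }0\leq l\leq p+3.
\end{equation}
No such equivalence is available, or used, for large $l$. Equation \eqref{NLS} is locally well posed in $\Hc^{p+1}$, and it propagates $\Hc^{p+3}$ regularity.

We measure higher regularity through time derivatives. Let $G_l$ be given by the chain rule, so that $\partial_t^lG(u)=G_l(u,\partial_tu,\ldots,\partial_t^lu)$. For $u^*\in\Hc^{p+1}$ we set
\begin{equation}
\label{Ecomp}
u_0=u^*,\qquad iu_{l+1}=Tu_l+G_l(u_0,\ldots,u_l),\qquad[u^*]_s=\max_{l\leq s}\|u_l\|_{p+1},
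\end{equation}
with $[u^*]_s=\infty$ as soon as one of these $u_l$ is not in $\Hc^{p+1}$.

\subsection{Non resonance condition}

\begin{hypothesis}
\label{H2}
For each $q\geq1$ there are $\gamma(q),\alpha(q)>0$ such that, for all $K\geq1$ and all $\kb\in\Z^K$ with $0<\sum|k_j|\leq q$,
$$
|k_1\lambda_1+\cdots+k_K\lambda_K|\geq\gamma(q)K^{-\alpha(q)} .
$$
\end{hypothesis}

Let $V_0\in C^\infty(X)$ satisfy Hypothesis \ref{H1}. On $\R^d$ we also assume that each derivative of $V_0$ grows at most polynomially. We fix $c_0>0$ and $\kappa\geq p+d+4$, and consider
\begin{equation}
\label{Erandom}
V_\omega=V_0+\sum_a\omega_aW_a .
\end{equation}
The $\omega_a$ are independent and uniformly distributed on $[-1,1]$. The functions $W_a$, and the size $|a|$ of an index, are defined as follows.
\begin{itemize}
\item If $X$ is closed, let $(e_m)_{m\geq1}$ be a real orthonormal eigenbasis of $-\Delta$, ordered by eigenvalue. We take $a=|a|=m$ and $W_a=c_0m^{-\kappa}e_m$.
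\item If $X=\R^d$, let $(e_m)$ be such a basis for $(\R/2\pi\Z)^d$, and let $\zeta\in C_c^\infty((-\pi,\pi)^d)$ be real and equal to $1$ on $[-2,2]^d$. We take $a=(z,m)$ with $z\in\Z^d$, and set $[z]=2+|z|$, $|a|=[z]m$ and
$$
W_a(x)=c_0\,|a|^{-\kappa}\,m^{-\log m/\log[z]}\,(\zeta e_m)(x-z).
$$
\end{itemize}
In both cases $\|e_m\|_{C^l}\leq C_lm^{l+1}$, and there are at most $C\Lambda^{d+1}$ indices with $|a|\leq\Lambda$. Therefore
\begin{equation}
\label{EW}
\|W_a\|_{C^l}\leq C_l|a|^{l+1-\kappa},\qquad\sum_{|a|\geq\Lambda}\|W_a\|_{\infty}\leq C/\Lambda .
\end{equation}
It follows that $V_\omega$ satisfies Hypothesis \ref{H1}, \eqref{Eweyl} and \eqref{Eequiv} uniformly in $\omega$. On $\R^d$, writing $m=[z]^\ell$ and using $\ell(l+1)-\ell^2\leq(l+1)^2/4$, we also get
\begin{equation}
\label{Etemp}
\forall\,\beta,\qquad|\partial^\beta(V_\omega-V_0)(x)|\leq C_\beta\,c_0\jx^{(|\beta|+1)^2/4-\kappa}.
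\end{equation}
So on $\R^d$ the potential $V_\omega$ is smooth, and it belongs to the same class as $V_0$.

\begin{theorem}
\label{Tgen}
For almost every $\omega$, the potential $V_\omega$ satisfies Hypothesis \ref{H2}, with exponents $\alpha(q)$ that do not depend on $\omega$.
\end{theorem}

This is proved in Section \ref{Sgen}.

\section{Statement of the result and applications}

\subsection{Main results}

\begin{theorem}
\label{Tmain}
Let $V$ satisfy Hypotheses \ref{H1} and \ref{H2}, and let $r\geq1$ be an integer. There are an integer $s$, depending only on $r$, $p$, $\mu$ and the exponents $\alpha(q)$, and constants $C,\eps_0>0$ with the following property. Let $\eps<\eps_0$, and let $u^0$ and $u^*$ satisfy
$$
[u^*]_s\leq\eps,\qquad\|u^0-u^*\|_{p+1}\leq\eps^s .
$$
Then the solution of \eqref{NLS} with $u(0)=u^0$ exists in $\Hc^{p+1}$ for $|t|\leq\eps^{-r}$, and on this interval
\begin{equation}
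\label{Eres}
\|u(t)\|_p\leq2\eps,\qquad\sum_jj^{\mu p}\,|I_j(u(t))-I_j(u^0)|\leq C\eps^{5/2}.
\end{equation}
\end{theorem}

For the proof we replace $u$ with $\eps u$. The Hamiltonian becomes $H^\eps=H_0+\eps^{-2}P(\eps\,\cdot)$, and the nonlinearity becomes $G^\eps=\eps^{-1}G(\eps\,\cdot)$. On bounded sets, $G^\eps$ and each of its derivatives are $O(\eps)$. Using $G^\eps$ in \eqref{Ecomp}, the assumptions read
$$
[u^*]_s\leq1,\qquad\|u^0-u^*\|_{p+1}\leq\eps^{s-1}.
$$
We put $\delta=\eps^{1/2}$, and we write $\Pi_K^\perp$ for the projection onto the modes $j>K$. All constants below are independent of $\eps$.

We use the following normal form result, which is proved in Section \ref{SNF}.

\begin{theorem}
\label{TNF}
Let $V$ satisfy Hypotheses \ref{H1} and \ref{H2}. Let $N\geq1$, and set $\sigma=1/(4\alpha(q))$ with $q=N+2$, and $K=\lfloor\eps^{-\sigma}\rfloor$. For small $\eps$ there is a canonical transformation $\tau$ such that
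$$
H^\eps\circ\tau=H_0+Z+R\quad\mbox{on }B(4),
$$
where $Z$ is a polynomial. It conjugates the two Hamiltonian systems, and the following holds for $y\in B(4)$.
\begin{itemize}
\item[(i)] The maps $\tau^{\pm1}:B(4)\to\Hc^p$ are smooth, with each derivative bounded uniformly in $\eps$, and $\|\tau^{\pm1}(y)-y\|_l\leq C\delta\|y\|_l$ for $l=p,p+1$.
\item[(ii)] $\|X_R(y)\|_p\leq C\delta^N$.
\item[(iii)] The map $Y(t,y)=S^tX_Z(S^{-t}y)$ is smooth from $\R\times B(4)$ to $\Hc^p$. This map and each of its derivatives are $O(\delta^2)$.
\item[(iv)] With $v=\Pi_K^\perp y$,
$$
|(v,X_Z(y))|\leq C\|v\|_0\|v\|_{p_0}^2,\qquad\sum_{j\leq K}j^{\mu p}|\{I_j,Z\}(y)|\leq C\|v\|_p^2 .
$$
\end{itemize}
\end{theorem}

We need two more lemmas. The first gives polynomial growth of one extra derivative.

\begin{lemma}
\label{Lgrowth}
Let $u\in C([0,t_*],\Hc^{p+1})$ solve the rescaled equation, with $\|u(0)\|_{p+1}\leq\rho$ and $\|u(t)\|_p\leq\rho$ on $[0,t_*]$. Then $\|u(t)\|_{p+1}\leq C_\rho(1+t)^{1/2}$ on $[0,t_*]$.
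\end{lemma}

\begin{Proof}
By density and continuous dependence we may assume $u(0)\in\Hc^{p+3}$. Let $n=p/2$. The equation and \eqref{Eprod} then give $u\in C^l([0,t_*],\Hc^{p+3-2l})$ for $l\leq n+1$, which justifies the computations below.

For $l\geq1$, the function $\partial_t^lG^\eps(u)$ is a sum of terms
\begin{equation}
\label{Eterm}
\dd^mG^\eps(u)(\partial_t^{l_1}u,\ldots,\partial_t^{l_m}u),\qquad l_i\geq1,\quad l_1+\cdots+l_m=l .
\end{equation}
By \eqref{Eprod} and induction on $l$,
\begin{equation}
\label{Edt}
\|\partial_t^lu\|_{p-2l}+\|\partial_t^lG^\eps(u)\|_{p-2l}\leq C,\qquad0\leq l\leq n .
\end{equation}
Let $w=\partial_t^nu$. The same induction with $p+1$ in place of $p$ gives $\|w(0)\|_1\leq C$. We have
$$
i\partial_tw=Tw+\dd G^\eps(u)w+f,
$$
where $f$ is a sum of terms \eqref{Eterm} with $l=n$ and $m\geq2$. Then $\partial_tf$ is a sum of such terms with $l=n+1$ and $m\geq2$. In each of them, the largest $l_i$ is at most $n$, so the corresponding factor is bounded in $L^2$. The other factors have $2l_i\leq n+1$, so they are bounded in $\Hc^{n-1}\subset L^\infty$. Hence $\|f\|_0+\|\partial_tf\|_0\leq C$.

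The real matrix $\dd G^\eps(u)$ is symmetric. Taking the scalar product of the equation with $\partial_tw$, we obtain
$$
\frac{\dd}{\dd t}\Big[(Tw,w)+(\dd G^\eps(u)w,w)+2(f,w)\Big]=\big(\partial_t[\dd G^\eps(u)]w,w\big)+2(\partial_tf,w).
$$
The right-hand side is bounded by \eqref{Edt}, and so $\|w(t)\|_1^2\leq C(1+t)$. Finally, the equation and \eqref{Edt} give
$$
\|\partial_t^lu\|_{p+1-2l}\leq C\|\partial_t^{l+1}u\|_{p-1-2l}+C\quad\mbox{for }l<n,
$$
and we descend from $l=n-1$ to $l=0$.
\end{Proof}

The second lemma says that the high modes are initially almost empty in the new variables.

\begin{lemma}
\label{Ltail}
In the situation of Theorem \ref{TNF}, let $s\geq N/(2\sigma\mu)$ and $[u^*]_s\leq1$. Then $\|\Pi_K^\perp\tau^{-1}(u^*)\|_0\leq C\delta^N$ for small $\eps$.
\end{lemma}

\begin{Proof}
Let $u$ be the solution with datum $u^*$. For small $\eps$ it satisfies $\|u(t)\|_{p+1}\leq2$ on $[0,1]$. We first show that it is bounded in $C^s([0,1],\Hc^{p+1})$. We use the following fact \cite[Chap.~6, Theorem 1.5]{Pazy}: a mild solution of a semilinear equation whose nonlinearity is $C^1$ in time and in the unknown is a classical solution, provided its datum is in the domain of the generator.

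Suppose that $l<s$, that $u\in C^l([0,1],\Hc^{p+1})$, and that $w=\partial_t^lu$ is a mild solution of
$$
i\partial_tw=Tw+G^\eps_l(u,\ldots,\partial_t^{l-1}u,w),\qquad w(0)=u_l .
$$
By \eqref{Ecomp} we have $Tu_l\in\Hc^{p+1}$. Hence $w\in C^1([0,1],\Hc^{p+1})$ and $\partial_tw(0)=u_{l+1}$. Differentiating the equation in $L^2$ gives the same situation at rank $l+1$. The uniform bounds follow from Duhamel's formula and Gronwall's lemma.

By (i), $y=\tau^{-1}(u)$ stays in $B(3)$ and is bounded in $C^s([0,1],\Hc^p)$. Fix $t\in[0,1]$ and put $z(t')=S^{t'}y(t-t')$ for $0\leq t'\leq t$. By (ii),
$$
\dot z=-Y(t',z)+O(\delta^N)\quad\mbox{in }\Hc^p,\qquad z(0)=y(t),\qquad z(t)=S^ty(0).
$$
Let $\Psi^{t}$ be the flow of $-Y$ from time $0$ to time $t$. Gronwall's lemma gives
$$
S^ty(0)=\Psi^t(y(t))+O(\delta^N),
$$
and by (iii) the map $t\mapsto\Psi^t(y(t))$ is bounded in $C^s([0,1],\Hc^p)$. Taking the finite difference of order $s$, we get
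$$
\|(S^h-1)^sy(0)\|_0\leq C(h^s+\delta^N),\qquad0\leq h\leq1/s .
$$
We square this and average over $0\leq h\leq1/\lambda_K$. For $j>K$, the mean of $|e^{-ih\lambda_j}-1|^{2s}$ over this interval is bounded below by a constant $c_s>0$. Thus $\|\Pi_K^\perp y(0)\|_0\leq C(\lambda_K^{-s}+\delta^N)$. By \eqref{Eweyl}, $\lambda_K^{-s}\leq C\eps^{\sigma\mu s}\leq C\delta^N$.
\end{Proof}

\begin{Proofof}{Theorem \ref{Tmain}}
We treat $t\geq0$, the other direction being identical. Apply Theorem \ref{TNF} with $N=3(p+1)(r+1)$, and take $s\geq\max(N+1,N/(2\sigma\mu))$.

Let $t_*\leq\eps^{-r}=\delta^{-2r}$ be such that the rescaled solution exists and stays in $B(3)$ on $[0,t_*]$. Put $y=\tau^{-1}(u)$, $v=\Pi_K^\perp y$ and $m(t)=\|v(t)\|_0$. Since $\tau^{-1}$ is Lipschitz, Lemma \ref{Ltail} gives $m(0)\leq C\delta^N$. Since $p\geq4p_0$, interpolation gives $\|v\|_{p_0}\leq Cm^{3/4}$. By (ii) and (iv),
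$$
m(t)\leq C\delta^N+C\int_0^t\big(m^{3/2}+\delta^N\big).
$$
As long as $m\leq\delta^{2N/3}$, the right-hand side is at most $C\delta^{N-2r}$. This is smaller than $\delta^{2N/3}$ because $N>6r$. Hence $m\leq\delta^{2N/3}$ on $[0,t_*]$.

Lemma \ref{Lgrowth} and (i) give $\|v\|_{p+1}\leq C\delta^{-r}$. Therefore
$$
\|v\|_p\leq\|v\|_0^{1/(p+1)}\|v\|_{p+1}^{p/(p+1)}\leq C\delta^{2r+2}\delta^{-r}=C\delta^{r+2}.
$$
This controls the actions with $j>K$. For $j\leq K$ we integrate $\frac{\dd}{\dd t}I_j(y)=\{I_j,Z+R\}(y)$ and use (ii) and (iv). Altogether,
$$
\sum_jj^{\mu p}|I_j(y(t))-I_j(y(0))|\leq C\delta^{-2r}(\delta^{2r+4}+\delta^N)\leq C\delta^4 .
$$
By (i), at each time,
$$
\sum_jj^{\mu p}|I_j(u)-I_j(y)|\leq\|u-y\|_p(\|u\|_p+\|y\|_p)\leq C\delta .
$$
Thus $\sum_jj^{\mu p}|I_j(u(t))-I_j(u^0)|\leq C\delta$. In particular $\|u(t)\|_p\leq2$ on $[0,t_*]$ for small $\eps$. So the solution cannot leave $B(3)$ before the time $\eps^{-r}$, and by Lemma \ref{Lgrowth} it cannot blow up in $\Hc^{p+1}$ before that time. Undoing the scaling gives \eqref{Eres}.
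\end{Proofof}

\subsection{Examples}

\subsubsection{Gross--Pitaevskii equation in a trap}

\begin{theorem}
\label{Ttrap}
Let $X=\R^d$ with $d\geq1$, and let $V_\omega$ be the smooth potential \eqref{Erandom}. For every $r\geq1$ there is an integer $s'$ such that, for almost every $\omega$, there are $C,\eps_0>0$ with the following property. For all $\eps<\eps_0$ and all $u^0$ with $\|u^0\|_{\Hc^{s'}}\leq\eps$, the solution of \eqref{NLS} with $V=V_\omega$ exists in $\Hc^{p+1}$ for $|t|\leq\eps^{-r}$, and satisfies
$$
\|u(t)\|_{\Hc^p}\leq C\eps,\qquad\sum_jj^{\mu p}|I_j(u(t))-I_j(u^0)|\leq C\eps^{5/2}.
$$
\end{theorem}

\begin{Proof}
By Theorem \ref{Tgen}, Theorem \ref{Tmain} applies for almost every $\omega$. Let $s$ be the integer it provides for the exponent $\lceil r\rceil+1$. By \eqref{Etemp}, for each $l$ there is $l'$, independent of $\omega$, such that $T$ maps $\Hc^{l'}$ boundedly into $\Hc^l$. The maps $G_i$ are smooth on every $\Hc^l$ with $l\geq p_0$, and they vanish at the origin. Hence there is $s'$ such that $[u^0]_s\leq C\|u^0\|_{\Hc^{s'}}$ on the unit ball of $\Hc^{s'}$. We apply Theorem \ref{Tmain} with $u^*=u^0$ and with $C\eps$ in place of $\eps$.
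\end{Proof}

For instance, $V_0$ may be $|x|^2$, an anisotropic quadratic form, or any polynomial with positive definite leading part. The nonlinearity may be $\pm|u|^{2n}u$ for any integer $n\geq1$. For every Schwartz function $\psi$, the lifespan of the solution with datum $\eps\psi$ then grows faster than any power of $1/\eps$.

\subsubsection{Schr\"odinger equation on a closed manifold}

Let $X$ be a torus, a sphere or any other closed manifold. Theorem \ref{Tmain} applies to almost every
$$
V_\omega=V_0+c_0\sum_m\omega_m\,m^{-\kappa}e_m .
$$
These potentials have finite smoothness. This cannot be avoided in Theorem \ref{Tgen}: for a $C^\infty$ potential on the circle, the gaps $\lambda_{2n+1}-\lambda_{2n}$ decay faster than any power of $n$ \cite{Hoc}, so Hypothesis \ref{H2} fails.

The condition $[u^*]_s<\infty$ is then a compatibility condition, as in a boundary value problem. It says that the solution is $C^s$ in time with values in $\Hc^{p+1}$. Such data are parametrized by a ball in the domain of a power of $T$. Indeed, $T$ is invertible by Hypothesis \ref{H2}. Given $\psi$ with $\|\psi\|_{p+1+2s}$ small, set $u_s=(-iT)^s\psi$ and rewrite \eqref{Ecomp} as
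$$
u_l=T^{-1}\big(iu_{l+1}-G_l(u_0,\ldots,u_l)\big),\qquad0\leq l<s .
$$
The linear part of this system is triangular with identity diagonal. By the implicit function theorem in $(\Hc^{p+1})^s$, it has a unique small solution. The datum $u^*=u_0$ satisfies
$$
[u^*]_s\leq C\|\psi\|_{p+1+2s},\qquad\|u^*-\psi\|_{p+1}\leq C\|\psi\|_{p+1+2s}^2 .
$$
Theorem \ref{Tmain} covers these data and a neighborhood of them in $H^{p+1}(X)$.

\section{Proof of the normal form result}
\label{SNF}

For $n\geq1$, let $\Pc_n$ be the space of real homogeneous polynomials $Q$ of degree $n+2$ on $\Hc^{p_0}$ such that $X_Q(y)=\widetilde X(y,\ldots,y)$, where $\widetilde X$ is a symmetric $\R$-multilinear map satisfying
$$
\|\widetilde X(y_0,\ldots,y_n)\|_l\leq C\sum_i\|y_i\|_l\prod_{i'\neq i}\|y_{i'}\|_{p_0},\qquad p_0\leq l\leq p+1 .
$$
We denote the best constant by $|Q|$. Up to sign, $X_{\{Q,Q'\}}$ is the Lie bracket of $X_Q$ and $X_{Q'}$. Hence $\{\Pc_n,\Pc_{n'}\}\subset\Pc_{n+n'}$, and
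\begin{equation}
\label{Ebra}
|\{Q,Q'\}|\leq C|Q|\,|Q'| .
\end{equation}
Since $S^t$ is an isometry for each norm, we also have
\begin{equation}
\label{Eav}
\Big|\int_\R f(t)\,Q\circ S^t\,\dd t\Big|\leq\|f\|_{L^1}|Q| .
\end{equation}

We fix a real even Schwartz function $\vartheta$ with integral $1$, whose Fourier transform is supported in $[-1,1]$. We define
$$
\langle Q\rangle=\int_\R\delta\,\vartheta(\delta t)\,Q\circ S^t\,\dd t .
$$

\begin{lemma}
\label{Lhom}
For $Q\in\Pc_n$ there is $\chi\in\Pc_n$ with $\{H_0,\chi\}=\langle Q\rangle-Q$ and $|\chi|\leq C\delta^{-1}|Q|$.
\end{lemma}

\begin{Proof}
The function $\Theta(t)=\int_{-\infty}^t\vartheta-\mathbf 1_{t>0}$ is integrable. Let $\chi=\int\Theta(\delta t)\,Q\circ S^t\,\dd t$. The bound follows from \eqref{Eav}. An integration by parts, which takes the jump of $\Theta$ into account, gives
$$
\{\chi,H_0\}=\int\Theta(\delta t)\,\partial_t(Q\circ S^t)\,\dd t=Q-\langle Q\rangle .
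$$
\end{Proof}

\begin{Proofof}{Theorem \ref{TNF}}
{\em Construction.} We show by induction on $n=1,\ldots,N+1$ that $H^\eps$ can be brought to the form
\begin{equation}
\label{Eind}
H_0+\sum_{m<n}\langle Q_m\rangle+\sum_{m=n}^NQ_m+R,\qquad Q_m\in\Pc_m,\quad|Q_m|\leq C\delta^{m+1},
\end{equation}
with $\|X_R\|_p\leq C\delta^N$ on $B(5+N-n)$. For $n=1$ this is the Taylor expansion of $\eps^{-2}P(\eps\,\cdot)$. Indeed, by \eqref{Etame} and \eqref{Eequiv}, the term of degree $m+2$ has norm $O(\eps^m)=O(\delta^{2m})$.

Assume \eqref{Eind}, and let $\chi$ be given by Lemma \ref{Lhom} for $Q=Q_n$. Then $|\chi|\leq C\delta^n$. For small $\eps$ and $|t|\leq1$, the flow $\varphi_\chi^t$ is a smooth symplectic map on any fixed ball of $\Hc^l$, $p_0\leq l\leq p$, with each derivative bounded uniformly in $\eps$. On bounded subsets of $\Hc^p$ we have $\|X_\chi(y)\|_l\leq C\delta\|y\|_l$ for $l=p,p+1$. Gronwall's lemma then gives $\|\varphi_\chi^t(y)-y\|_l\leq C\delta\|y\|_l$. Solutions in $\Hc^p$ are $C^1$ curves in $\Hc^{p-2}$, so $\varphi_\chi^1$ transforms Hamilton's equations in the usual way.

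We compose \eqref{Eind} with $\varphi_\chi^1$ and expand by Taylor's formula, using $\frac{\dd}{\dd t}F\circ\varphi_\chi^t=\{F,\chi\}\circ\varphi_\chi^t$. The term $\{H_0,\chi\}=\langle Q_n\rangle-Q_n$ turns $Q_n$ into $\langle Q_n\rangle$. By \eqref{Ebra}, a bracket with $\chi$ sends an element of $\Pc_m$ of norm $O(\delta^{m+1})$ to an element of $\Pc_{m+n}$ of norm $O(\delta^{m+n+1})$. We stop each expansion when the index exceeds $N$. We put the integral remainders, together with $R\circ\varphi_\chi^1$, into the new $R$. Its bound follows from $X_{F\circ\varphi}=(\dd\varphi)^{-1}X_F\circ\varphi$. This proves \eqref{Eind} at rank $n+1$.

Let $\tau$ be the composition of these $N$ flows, and let $Z=\sum_{m\leq N}\langle Q_m\rangle$. Then (i) and (ii) hold. The map $Y(t,\cdot)$ is the Hamiltonian vector field of
$$
Z\circ S^{-t}=\sum_m\int\delta\,\vartheta(\delta(t'+t))\,Q_m\circ S^{t'}\,\dd t' .
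$$
Derivatives in $t$ fall on $\vartheta$, so (iii) follows from \eqref{Eav}.

\medskip
{\em Proof of (iv).} By density we may assume that $y$ has finitely many modes. We expand $Z$ in monomials in the variables $\xi_j,\bar\xi_j$. Each monomial has at most $q=N+2$ factors. Let $k_j$ be its degree in $\xi_j$ minus its degree in $\bar\xi_j$, and let $\Omega=\sum k_j\lambda_j$. The operation $\langle\cdot\rangle$ multiplies the monomial by $\hat\vartheta(\Omega/\delta)$. So every monomial of $Z$ has $|\Omega|\leq\delta$.

Call a factor {\em high} if its index exceeds $K$. Consider a monomial of $Z$ that does not contain both a high $\xi_j$ and a high $\bar\xi_{j'}$. Its high frequencies all enter $\Omega$ with the same sign, so \eqref{Eweyl} shows that all its indices are at most $CK$. If $\kb\neq0$, Hypothesis \ref{H2} gives
$$
|\Omega|\geq\gamma(q)(CK)^{-\alpha(q)}\geq c\,\eps^{1/4}>\delta
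$$
for small $\eps$, which is impossible. Hence $\kb=0$, and the monomial is a product of actions $I_j$ with $j\leq K$.

Write $Z=\sum_iZ^{(i)}$, where $Z^{(i)}$ has degree $i$ in $v=\Pi_K^\perp y$. We have shown that $Z^{(0)}$ depends only on the actions, that $Z^{(1)}=0$, and that $Z^{(2)}$ is invariant under $v\mapsto e^{i\theta}v$. Consequently
$$
\{\|v\|_0^2,Z^{(0)}+Z^{(1)}+Z^{(2)}\}=0,\qquad\{I_j,Z^{(0)}+Z^{(1)}\}=0\quad(j\leq K).
$$
Expand $X_Z((y-v)+v)$ by multilinearity, and let $X''$ be the sum of the terms of degree at least two in $v$. The two identities say that only $X''$ contributes to $(v,X_Z(y))$, and to $\{I_j,Z\}(y)$ for $j\leq K$. We have $\|X''\|_l\leq C\|v\|_l^2$ for $l=p_0$ and $l=p$. Now (iv) follows from the Cauchy--Schwarz inequality.
\end{Proofof}

\section{Proof of the non resonance result}
\label{Sgen}

In this section we prove Theorem \ref{Tgen}. We write $T_\omega=-\Delta+V_\omega$. The letter $J$ denotes an integer with $J\geq2$, so that constants can be absorbed into powers of $J$. Constants do not depend on $J$ or $\omega$.

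\subsection{Approximation of test functions}

We fix $r_0\in(0,1]$ smaller than half the injectivity radius of $X$.

\begin{lemma}
\label{Lapp}
Let $\phi$ be a real normalized eigenfunction of $T_\omega$ for the eigenvalue $\lambda_{J-1}$. There is a point $x_0$, with $|x_0|\leq J^C$ if $X=\R^d$, such that the following holds, where $U$ is the ball of radius $r_0$ about $x_0$.
\begin{itemize}
\item[(i)] $|\phi(x_0)|\geq J^{-C}$.
\item[(ii)] For every $A\geq1$ there is $D$, independent of $J$, $\omega$ and $\phi$, such that each $w\in C_c^\infty(U,\C)$ with $\|w\|_{C^{4d}}\leq J^A$ admits coefficients $c_a$ with
\begin{equation}
\label{Eapp}
\Big\|w-\sum_{|a|\leq J^D}c_aW_a\Big\|_\infty\leq J^{-A},\qquad\sum_a|c_a|\leq J^D .
\end{equation}
\end{itemize}
\end{lemma}

\begin{Proof}
If $X$ is closed, we take a point where $|\phi|$ is maximal. The coefficients of $w$ in the basis $(e_m)$ are $O(J^Am^{-4})$, and $\|e_m\|_\infty\leq Cm$. Truncating the series at a large power of $J$ gives (ii).

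Let $X=\R^d$. Eigenfunctions decay exponentially, and they satisfy the virial identity $2\int|\nabla\phi|^2=\int(x\cdot\nabla V_\omega)\phi^2$. Hypothesis \ref{H1} therefore gives $\lambda_{J-1}\leq C\int\jx^\nu\phi^2$. Using $\jx\geq1$, \eqref{Eweyl} and \eqref{Eequiv}, we get
$$
\int\jx^\nu\phi^2\geq cJ^\mu,\qquad\int\jx^{2\nu}\phi^2\leq\|\phi\|_{\Hc^2}^2\leq CJ^{2\mu}.
$$
By the Paley--Zygmund and Markov inequalities, a fixed proportion of the measure $\phi^2\dd x$ lies in a region $c'J^\mu\leq\jx^\nu\leq C'J^\mu$. This region has volume at most $J^C$, so it contains a point $x_0$ satisfying (i).

Let $z\in\Z^d$ be a lattice point nearest to $x_0$. Since $[z]\geq2$, we have $J^{c}\leq[z]\leq J^C$ for some $c>0$. We expand $w(z+\cdot)$ in Fourier series, truncate as before at $m\leq J^{D'}$, and multiply by $\zeta$. For these $m$ we have $\log m/\log[z]\leq D'/c$. So the weight in the definition of $W_{(z,m)}$ is bounded below by a negative power of $J$, and (ii) follows.
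\end{Proof}

\subsection{Level spacing}

\begin{proposition}
\label{Pgap}
For all $j\geq1$ and $\eta>0$, we have $\Pb(\lambda_{j+1}-\lambda_j\leq\eta)\leq(j+1)^C\eta$.
\end{proposition}

\begin{Proof}
Let $J=j+1$, and let $\phi,\psi$ be any real orthonormal eigenfunctions for $\lambda_j,\lambda_{j+1}$. As in the qualitative theory (see \cite{Alb,Ner}), we look at the functions $\phi^2-\psi^2$ and $\phi\psi$.

At the point $x_0$ of Lemma \ref{Lapp} we have $|(\phi+i\psi)^2|\geq J^{-C}$. By \eqref{Eequiv}, the $C^1$ norm of this function is at most $J^C$. We integrate it against a bump function of integral $1$ supported in a ball of radius $J^{-C'}$ about $x_0$, and we approximate the bump using \eqref{Eapp}. This gives a constant $C_1$ such that
\begin{equation}
\label{Esplit}
\sum_{|a|\leq J^{C_1}}\Big[\Big(\int W_a(\psi^2-\phi^2)\Big)^2+\Big(\int W_a\phi\psi\Big)^2\Big]\geq J^{-C_1}.
\end{equation}

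We now let one coordinate $t=\omega_a$ vary in $[-1,1]$ and freeze the others. By Rellich's theorem \cite[Chap.~VII, Theorem 3.9]{Kato}, the eigenvalues and an orthonormal eigenbasis can be parametrized analytically in $t$. Outside a countable set of $t$, two branches that meet are identical. For such $t$, differentiating the eigenvalue equation shows that the compression of $W_a$ to each eigenspace is a scalar. By Fubini's theorem, for almost every $\omega$ this holds for all $a$. If $\lambda_j=\lambda_{j+1}$, it contradicts \eqref{Esplit}. So the spectrum is almost surely simple.

By the min-max principle, $E_j=\lambda_1+\cdots+\lambda_j$ is a concave function of $t$, and $|E_j'|\leq Cj$. Hence $E_j'$ has total variation at most $Cj$. Let $f=\lambda_{j+1}-\lambda_j$. Where the spectrum is simple, perturbation theory gives $f'=\int W_a(\phi_{j+1}^2-\phi_j^2)$ and
$$
-E_j''=2\sum_{i\leq j<l}\frac{(\int W_a\phi_i\phi_l)^2}{\lambda_l-\lambda_i}\geq\frac2f\Big(\int W_a\phi_j\phi_{j+1}\Big)^2 .
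$$
So, for almost every choice of the frozen coordinates,
$$
\int_{\{f\leq\eta\}}\Big(\int W_a\phi_j\phi_{j+1}\Big)^2\dd t\leq Cj\eta .
$$
Moreover $f=E_{j+1}-2E_j+E_{j-1}$, with $E_0=0$. Thus the supremum and the total variation of $f'$ are at most $Cj$. An integration by parts gives
$$
\int_{\{f\leq\eta\}}(f')^2\,\dd t=\int_{-1}^1\big(\min(f,\eta)\big)'f'\,\dd t\leq Cj\eta .
$$
We integrate these two bounds over the other coordinates and sum over $|a|\leq J^{C_1}$. Comparison with \eqref{Esplit} gives the result.
\end{Proof}

\subsection{Non degeneracy of the small divisors}

For $B\geq1$, let
$$
\Gc(J,B)=\{\,\omega\;|\;\lambda_{j+1}-\lambda_j\geq J^{-B}\mbox{ for all }j<J\,\}.
$$
By Proposition \ref{Pgap}, there is $C_0\geq 0$ such that
\begin{equation}
\label{EG}
\Pb(\omega\notin\Gc(J,B))\leq J^{C_0-B}.
\end{equation}
Let $\mathcal K(J,q)$ be the set of $\kb\in\Z^{J-1}$ with $k_{J-1}\neq0$ and $\sum|k_j|\leq q$. For $\kb\in\mathcal K(J,q)$ and $\omega\in\Gc(J,B)$ we set
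$$
F(w)=\sum_jk_j\lambda_j(T_\omega+w).
$$
By the perturbation theory of isolated simple eigenvalues, $F$ extends holomorphically to the ball $\|w\|_\infty<J^{-B}/4$ of $L^\infty(X,\C)$, where $|F(w)-F(0)|\leq q$. Cauchy's estimates give, for $n\geq1$,
\begin{equation}
\label{Ecauchy}
\|\dd^nF(w)\|\leq q\,(8nJ^B)^n\quad\mbox{for}\quad\|w\|_\infty\leq J^{-B}/8 .
\end{equation}

\begin{proposition}
\label{Pnd}
For all $q$ and $B$ there is an integer $L$ with the following property. For all $J\geq2$, $\kb\in\mathcal K(J,q)$ and $\omega\in\Gc(J,B)$, there are $n\in[2,L]$ and indices $a_1,\ldots,a_n$ with $|a_i|\leq J^L$ such that
$$
|\dd^nF(0)(W_{a_1},\ldots,W_{a_n})|\geq J^{-L}.
$$
\end{proposition}

\begin{Proof}
Suppose not. Then for each $L$ there is a triple $(J,\kb,\omega)$ for which all these derivatives are smaller than $J^{-L}$. In the rest of the proof every object depends on $L$ through this triple. We do not assume that $J$ tends to infinity. We use the following terms.
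\begin{itemize}
\item A sequence of numbers is {\em moderate} if, for some $C$, its modulus is at most $J^C$ for all large $L$.
\item It is {\em negligible} if, for every $A$, its modulus is at most $J^{-A}$ for all large $L$.
\item A sequence of functions $w$ is {\em accessible} if, for every $A$, there is $D$ such that \eqref{Eapp} holds for all large $L$.
\end{itemize}
Accessible sequences have moderate $L^\infty$ norms. For fixed $n\geq2$ and accessible $w_1,\ldots,w_n$,
\begin{equation}
\label{Eneg}
\dd^nF(0)(w_1,\ldots,w_n)\quad\mbox{is negligible.}
\end{equation}
Indeed, replace each $w_i$ with its approximation \eqref{Eapp}. By \eqref{Ecauchy} the error is at most $J^{C-A}$, with $C$ independent of $A$. The remaining term is at most $J^{nD-L}$ for large $L$.

\medskip
{\em Step 1: smoothing the potential.} Let $w_*=-\sum_{|a|>J^{D_0}}\omega_aW_a$. By \eqref{EW}, $w_*$ is accessible, and we can fix $D_0$ so that $\|w_*\|_\infty\leq J^{-B-1}/8$. We claim that $Q=\dd^2F(w_*)$ is negligible on every pair of accessible sequences $w,w'$.

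By \eqref{Ecauchy}, the function $t\mapsto\dd^2F(tw_*)(w,w')$ is holomorphic and bounded by some $J^C$ on the disc $|t|\leq J$. At $t=1$ it therefore differs from its Taylor polynomial of degree $n$ by at most $J^{C-n}$. Each Taylor coefficient is negligible by \eqref{Eneg}. As $n$ is arbitrary, the claim follows.

We have $V_\omega+w_*=V_{\tilde\omega}$, where $\tilde\omega$ is the truncation of $\omega$. From now on $T$, $\lambda_j$ and $\phi_j$ refer to $\tilde\omega$. The gaps $\lambda_{j+1}-\lambda_j$ with $j<J$ are at least $J^{-B}/2$. Let $x_0$ and $U$ be given by Lemma \ref{Lapp} for $\phi_{J-1}$. By \eqref{EW} and the assumption on $V_0$, each $C^l$ norm of $V_{\tilde\omega}$ on the ball of radius $2r_0$ about $x_0$ is moderate. By interior elliptic regularity, so is each $C^l(U)$ norm of $\phi_j$, uniformly in $j<J$.

Let $R_j$ be the inverse of $T-\lambda_j$ on $\phi_j^\perp$, extended by $R_j\phi_j=0$. Its norm on $L^2$ is at most $2J^B$. Second order perturbation theory gives
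\begin{equation}
\label{EQ}
Q(w,w')=-2\sum_jk_j\int w'\phi_j\,R_j(w\phi_j).
\end{equation}

\medskip
{\em Step 2: oscillating test functions.} We use normal coordinates centered at $x_0$. Fix a unit vector $\theta\in\R^d$, and put $\Phi=\theta\cdot x$. Set $\rho=|\nabla\Phi|^2$, which is bounded below on $U$, and $M=-2i\nabla\Phi\cdot\nabla-i\Delta\Phi$. Then
\begin{equation}
\label{Econj}
h^2e^{-i\Phi/h}(T-\lambda_j)e^{i\Phi/h}=\rho+hM+h^2(T-\lambda_j).
\end{equation}
Let $U'$ be the ball of radius $r_0/2$ about $x_0$. Let $b_0\in C_c^\infty(U)$ be a cut-off function, fixed in these coordinates, that equals $1$ on $U'$. Let $b\in C_c^\infty(U')$ have moderate $C^l$ norm for each $l$. For a fixed $A\geq1$ we take
$$
h=J^{-A},\qquad w=b_0e^{i\Phi/h},\qquad w'=be^{-i\Phi/h}.
$$
Both sequences are accessible by Lemma \ref{Lapp}. Define $f_{j,-1}=0$, $f_{j,0}=b_0\phi_j/\rho$ and
$$
f_{j,n}=-\rho^{-1}\big(Mf_{j,n-1}+(T-\lambda_j)f_{j,n-2}\big).
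$$
These functions are supported in $U$, do not depend on $h$, and have moderate $C^l$ norms. In the estimates that follow, the exponent $C$ depends on $n$ and $b$, but {\em not on $A$}.

By \eqref{Econj}, the function $\psi=h^2e^{i\Phi/h}\sum_{l\leq n+2}h^lf_{j,l}$ satisfies
$$
(T-\lambda_j)\psi=w\phi_j+O(h^{n+3}J^C)\quad\mbox{in }L^2 .
$$
Since $\nabla\Phi$ does not vanish, repeated integration by parts gives $\int\psi\phi_j=O(h^{n+3}J^C)$. Applying $R_j$, we find
\begin{equation}
\label{Ewkb}
R_j(w\phi_j)=h^2e^{i\Phi/h}\sum_{l\leq n}h^lf_{j,l}+O(h^{n+3}J^C)\quad\mbox{in }L^2 .
\end{equation}
As $(T-\lambda_j)\phi_j=0$, we have $f_{j,n}=D_n\phi_j$ on $U'$, where
$$
D_{-1}=0,\qquad D_0=\rho^{-1},\qquad D_n=-\rho^{-1}\big(MD_{n-1}+[T,D_{n-2}]\big).
$$
These differential operators {\em do not depend on $j$}, and their coefficients have moderate $C^l$ norms. The commutator has order at most $n-1$. So $D_n$ has order $n$, and its principal part is that of $\rho^{-n-1}(2i\nabla\Phi\cdot\nabla)^n$.

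Put $\Sigma_n=\sum_jk_j\phi_jD_n\phi_j$. By \eqref{EQ} and \eqref{Ewkb},
$$
Q(w,w')=-2h^2\sum_{l\leq n}h^l\int b\,\Sigma_l+O(h^{n+3}J^C).
$$
The left-hand side is negligible for each $A$. Suppose that $\int b\,\Sigma_l$ is negligible for all $l<n$. Dividing by $h^{n+2}$, we see that $\int b\,\Sigma_n$ is the sum of a negligible term and a term $O(J^{C-A})$. As $A$ is arbitrary, it is negligible. By induction this holds for all $n$.

Now let $b$ be a nonnegative bump function of integral $1$, supported within distance $J^{-A'}$ of $x_0$. Then $|\Sigma_n(x_0)-\int b\,\Sigma_n|\leq J^{-A'}\|\Sigma_n\|_{C^1(U')}$. As $A'$ is arbitrary, $\Sigma_n(x_0)$ is negligible for each $n$ and each $\theta$.

\medskip
{\em Step 3: separating the eigenfunctions.} Let $\Gamma_\beta=\sum_jk_j\phi_j(x_0)\partial^\beta\phi_j(x_0)$. At $x_0$ we have $\rho=1$ and $\nabla\Phi=\theta$, so
$$
\Sigma_n(x_0)=(2i)^n\sum_{|\beta|=n}\frac{n!}{\beta!}\theta^\beta\Gamma_\beta+\sum_{|\beta|<n}c_\beta\Gamma_\beta
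$$
with moderate $c_\beta$. A homogeneous polynomial of degree $n$ is determined linearly by its values at a fixed finite set of unit vectors. By induction on $|\beta|$, every $\Gamma_\beta$ is therefore negligible.

Finally, let $\mathcal D=\prod_l(T-\lambda_l)$, where the product runs over the $l<J-1$ with $k_l\neq0$. This is a differential operator of order at most $2q$ with moderate coefficients. Hence the quantity
$$
\sum_jk_j\phi_j(x_0)(\mathcal D\phi_j)(x_0)=k_{J-1}\,\phi_{J-1}(x_0)^2\prod_l(\lambda_{J-1}-\lambda_l)
$$
is negligible. But by Lemma \ref{Lapp} its modulus is at least $J^{-2C}(J^{-B}/2)^q$. This is a contradiction.
\end{Proof}

\subsection{Measure estimate}

\begin{Proofof}{Theorem \ref{Tgen}}
Write $\Omega_\kb(\omega)=\sum k_j\lambda_j(T_\omega)$. Fix $q$ and $B$, and let $L$ be given by Proposition \ref{Pnd}. We first show that, for $\kb\in\mathcal K(J,q)$ and $0<\eta\leq1$,
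\begin{equation}
\label{Emeas}
\Pb\big(\omega\in\Gc(J,B)\mbox{ and }|\Omega_\kb|\leq\eta\big)\leq J^{C}\eta^{1/L},
\end{equation}
where $C$ depends on $q$ and $B$.

Freeze the coordinates with $|a|>J^L$. Cut the cube of the remaining coordinates into small cubes of side $\ell=J^{-D}$, where $D$ is a large integer. Consider a small cube that contains a point of $\Gc(J,B)$. By Proposition \ref{Pnd} and the polarization formula, there are $n\in[2,L]$ and a nonzero integer vector $e$ with $|e|_1\leq L$ such that $|\partial_e^n\Omega_\kb|\geq J^{-L}$ at that point.

Over the small cube, the potential varies by at most $C\ell$ in $L^\infty$. By \eqref{Ecauchy}, if $D$ is large in terms of $q$ and $B$, then $\Omega_\kb$ is smooth and $|\partial_e^n\Omega_\kb|\geq J^{-L}/2$ on the whole small cube.

We use the classical sublevel estimate: if a real function satisfies $|f^{(n)}|\geq m$ on an interval, then $\{|f|\leq\eta\}$ has measure at most $C_n(\eta/m)^{1/n}$. We apply it on each line $t\mapsto\omega+te$. The orthogonal projection of the small cube along $e$ has measure $|e|_1/(\ell|e|_2)$ times the volume of the cube. So the proportion of the small cube on which $|\Omega_\kb|\leq\eta$ is at most $C\ell^{-1}(\eta J^L)^{1/n}$. Summing over the small cubes and integrating over the frozen coordinates gives \eqref{Emeas}.

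For a fixed $\kb\neq0$, we let $\eta\to0$ in \eqref{Emeas} and then $B\to\infty$ in \eqref{EG}. This shows that almost surely $\Omega_\kb\neq0$ for all $\kb\neq0$.

Now take $B=C_0+2$ and $\eta=J^{-\alpha}$. The set $\mathcal K(J,q)$ has at most $(2J)^q$ elements. If $\alpha=\alpha(q)$ is large enough, \eqref{EG} and \eqref{Emeas} give
$$
\Pb\big(|\Omega_\kb|\leq J^{-\alpha}\mbox{ for some }\kb\in\mathcal K(J,q)\big)\leq2J^{-2}.
$$
By the Borel--Cantelli lemma, almost surely this event occurs for only finitely many $J$. The finitely many corresponding divisors are nonzero, and we absorb them into $\gamma(q)$. Intersecting over all $q$ gives Hypothesis \ref{H2}.
\end{Proofof}

\end{document}
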